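\documentclass[10pt,letterpaper]{article}
\usepackage[left=1in,right=1in,top=1.3in,bottom=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bS}{\mathbf{S}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Hc}{\mathrm{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tot}{Tot}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
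\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{fact}[theorem]{Fact}

\title{Vanishing lines, norms, and the smash product theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
This paper shows that, at every height $n$ and prime $p$, the uniform horizontal vanishing line of the
$E_n$-local Adams spectral sequence lies at filtration $p^{\lfloor n/(p-1)\rfloor}$, up to a factor
of $O(n^3)$.
\end{abstract}

\begin{figure}[h]
\centering
\begin{tabular}{||l l l||}
\hline
quantity&at least&at most\\
\hline
nilpotence order of the Euler class $a_\lambda$ for $C_p$ acting on $E_n$&$p^f/2$&$p^{f+1}+1$\\
\hline
$\MU$-exponent of $E_n^{hF}$, for $1\neq F\subseteq\St_n$ a finite $p$-group&$p^f$&$3|F|p^f$\\
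\hline
$\MU$-exponent or $E_n$-exponent of $L_n\bS$&$p^f$&$600\,n^3p^f$\\
\hline
\end{tabular}
\caption{The bounds, with $f=\lfloor n/(p-1)\rfloor$. In the first two rows $p-1$ divides $n$. The
last row holds for all $n\geq1$.}
\end{figure}

\section{Introduction}

Several basic convergence theorems in stable homotopy theory have the form
$$\text{``the filtration is nilpotent''}\Rightarrow\text{``some page has a horizontal vanishing line''},$$
and they identify neither the page nor the line. The main example is the smash product theorem of
Hopkins and Ravenel~\cite[Chap.~8]{ravenel}, on which descent in chromatic homotopy theory rests.

Fix a prime $p$. Let $E_n$ be Morava $E$-theory of height $n$, let $L_n$ be localization at $E_n$, and
let $\GG_n$ be the extended Morava stabilizer group. If $p-1$ divides $n$, the descent spectral sequence
\begin{equation}\label{eq:descent}
\E_2^{s,t}=\Hc^s(\GG_n,\pi_tE_n)\Rightarrow\pi_{t-s}L_{K(n)}\bS
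\end{equation}
is nonzero in arbitrarily high filtration $s$. Convergence criteria which ask for a bounded initial page,
such as the one in Antieau's account of d\'ecalage~\cite[Sec.~6]{antieau}, do not apply to it.
Hopkins and Ravenel show that $s$ becomes bounded after finitely many turns of the page or, in the
language of~\cite{antieau}, after finitely many d\'ecalages. Their proof passes through the thick
subcategory theorem and gives no estimate for how many. The aim of this paper is to find the order of
magnitude of that number.

\begin{definition}
For a homotopy ring spectrum $A$, put $I_A=\fib(\bS\to A)$. The $A$-Adams filtration of a spectrum $X$ is
$\F^s_AX=I_A^{\otimes s}\otimes X$ for $s\geq0$, extended constantly to $s\leq0$. The exponent
$\exp_A(X)$ is the least $N$ such that $\F^N_AX\to X$ is null; see~\cite{mathew,mnn}.
\end{definition}

The theorem of Hopkins and Ravenel says that $\exp_{E_n}(L_n\bS)$ is finite.

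\begin{theorem}[See Theorems~\ref{thm:upper} and~\ref{thm:lower}]\label{thm:main}
Let $p$ be a prime, let $n\geq1$, and set $f=\lfloor n/(p-1)\rfloor$. Then
$$p^f\ \leq\ \exp_\MU(L_n\bS)\ \leq\ \exp_{E_n}(L_n\bS)\ \leq\ 600\,n^3p^f.$$
In particular, the $n$th root of either exponent tends to $p^{1/(p-1)}$ as $n\to\infty$.
\end{theorem}

The middle inequality holds because $E_n$ is complex orientable.

\begin{corollary}[See Lemma~\ref{lem:line} and Proposition~\ref{prop:long}]\label{cor:main}
Let $N=600\,n^3p^f$. For every spectrum $X$, the $E_n$-Adams spectral sequence of $L_nX$ and its
$K(n)$-local variant satisfy $\dd_r=0$ for $r>N$ and $\E_{N+1}^{s,*}=0$ for $s\geq N$. On the other hand,
if $p-1$ divides $n$, then~\eqref{eq:descent} has a nonzero $\dd_r$ with $r>p^f$.
\end{corollary}

The exponential factor comes from the subgroups of order $p$. Let $\St_n\subseteq\GG_n$ be the
automorphism group of the Honda formal group and let $a_\lambda$ be the Euler class of a faithful complex
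character of $C_p$.

\begin{theorem}[See Corollary~\ref{cor:euler} and Proposition~\ref{prop:nonzero}]\label{thm:main_euler}
Suppose that $n=(p-1)f$ and let $C_p\subseteq\St_n$ act on $E_n$. Then $a_\lambda^s$ vanishes in $E_n$ if
$s>p^{f+1}$, and it does not vanish if $2s\leq p^f$.
\end{theorem}

The vanishing requires no computation of group cohomology. Let $\zeta$ generate $C_p$ and let $y$ be a
coordinate on the formal group, viewed as a class on $\CP^q$ with $q=p^f$. The external norm of $\zeta y-y$
is a class on $(\CP^q)^p$. Its restriction to the diagonal is a transfer, and away from the diagonal the
action is free, so a bounded power of $a_\lambda$ kills it. But it pairs to a unit against another norm.
The passage from finite subgroups to $\GG_n$ costs only a polynomial factor. It uses the d\'ecalage of a
descent filtration and Scheiderer's theorem on Farrell cohomology. The lower bound is a sparseness argument.

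When $p-1>n$, the $\E_2$-page for $L_n\bS$ already vanishes above $s=n^2+n$~\cite{hovey-sadofsky}. The
explicit results at small primes mostly concern finite subgroups. Hopkins and Miller computed the spectral
sequence for $C_p$ at height $p-1$; see~\cite{nave}. At $p=2$, Hahn and Shi~\cite{hahn-shi} computed it at
all heights. This gives a sharper form of Theorem~\ref{thm:main_euler} at that prime, and we quote it for the
lower bounds there. Duan, Li, and Shi~\cite{duan-li-shi} deduced explicit vanishing lines for all finite
subgroups at $p=2$ by taking norms of Euler classes, and Proposition~\ref{prop:finite} is their argument.
These works rely on Real bordism. We know of no earlier explicit bound for the local spheres that holds at
all heights, and of no published bound for $C_p$ at odd primes and all heights.

\paragraph{Additional related work.}
The principle that a norm is Euler torsion when its geometric fixed points vanish is central
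to~\cite{hhr}. Hill, Hopkins, and Ravenel have also announced a description of $\pi_*E_n$ as a $C_p$-module
at odd primes and predicted the differentials. The classes $t_j$ of Section~\ref{sec:sparse} are suggested by
that picture, and we prove what we need about them. The use of Farrell cohomology to reduce to normalizers is
standard for Morava stabilizer groups; see~\cite{henn,blllsz}. For the unlocalized sphere, the corresponding
problem is the Hopkins--Smith vanishing conjecture (see~\cite{burklund}), which is not addressed here. We use
the qualitative theorem of Hopkins and Ravenel in setting up descent, so this paper does not give a new proof of
it. We do not claim that the factor $n^3$ is optimal.

\section{Exponents}\label{sec:exponents}

All spectra are $p$-local. Fix $n\geq1$, write $I=I_{E_n}$, and let $E_0=\mathrm{H}\bQ$. A map $g$ is
phantom if $Y\otimes g$ is zero on homotopy groups for every spectrum $Y$.

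\begin{definition}
The weak exponent $\eps(X)$ is the least $N$ such that $I^{\otimes N}\otimes X\to X$ is phantom.
\end{definition}

\begin{lemma}\label{lem:formal}
Let $e$ denote either $\exp_A$ or $\eps$.
\begin{enumerate}
\item[{\em (i)}] The value of $e$ does not increase under shifts, retracts, or tensoring with a spectrum,
and $e(X\oplus X')=\max(e(X),e(X'))$.
\item[{\em (ii)}] For a fiber sequence $X'\to X\to X''$, one has $e(X)\leq e(X')+e(X'')$.
\item[{\em (iii)}] $\exp_{E_n}(X)\leq2\eps(X)$.
\item[{\em (iv)}] $\exp_\MU(E_k)\leq1$ and $\eps(E_k)\leq1$ for $0\leq k\leq n$.
\item[{\em (v)}] If $X_N\to\cdots\to X_0$ are maps which become null after tensoring with $A$, and if
$\exp_A(X_0)\leq N$, then their composite is null.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is clear. For (ii), going down $e(X'')$ steps in the filtration of $X$ produces a map, or a homotopy
class, which lifts to the filtration of $X'$, and $e(X')$ further steps kill it. Part (iii) holds because a
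composite of two phantom maps is null~\cite{christensen-strickland}. In (iv), $E_k$ is a retract of
$\MU\otimes E_k$. Moreover, $\pi_*(E_k\otimes E_n)$ is faithfully flat over $\pi_*E_k$, since $E_n$ is
Landweber exact and its formal group attains every height $\leq n$. Hence
$E_k\otimes Y\to E_n\otimes E_k\otimes Y$ is injective on homotopy groups for all $Y$. In (v), each
$X_{i+1}\to X_i$ lifts to $I_A\otimes X_i$, so the composite lifts to $\F^N_AX_0$.
\end{proof}

\begin{lemma}\label{lem:line}
Let $\F^\star$ be a filtered spectrum, constant in weights $\leq0$, such that $\F^{s+N}\to\F^s$ is null for all
$s\geq0$. Then $\dd_r=0$ for $r>N$ and the $\E_{N+1}$-page vanishes in weights $s\geq N$.
\end{lemma}

\begin{proof}
Write $\gr^{[i,j)}=\F^i/\F^j$. The weight $s$ part of the $r$th page is the image of
$\pi_*\gr^{[s,s+r)}\to\pi_*\gr^{[s-r+1,s+1)}$; see~\cite[Sec.~4]{antieau}. If $r>N$, the boundary of a class in
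$\pi_*\gr^{[s,s+r)}$ maps to zero in $\pi_*\F^{s+1}$. Thus $\dd_r=0$, and the image of the class in $\pi_*\gr^s$
lifts to $\pi_*\F^s$. If $s\geq N$, this lift dies in $\pi_*\F^{s-N}$, so the class is zero in
$\pi_*\gr^{[s-N,s+1)}$.
\end{proof}

Since $L_n$ is smashing, the lemma applies with $N=\exp_{E_n}(L_n\bS)$ to $\F^\star_{E_n}L_nX$ for every $X$, and
also to the $K(n)$-localization of this filtration.

\section{Morava $E$-theory}\label{sec:morava}

This section collects standard material. Fix a height $1\leq k\leq n$ and write $E=E_k$ for the theory attached to
the Honda formal group over $\bF_{p^k}$. It is an $\mathbf{E}_\infty$-ring with an action of
$\GG=\GG_k=\St_k\rtimes\mathrm{Gal}(\bF_{p^k}/\bF_p)$~\cite{goerss-hopkins}. Let $\fm\subseteq\pi_*E$ be the
maximal homogeneous ideal. The group $\St_k$ is the unit group of the maximal order in a central division algebra of
degree $k$ over $\bQ_p$, so it is a compact $p$-adic Lie group of dimension $k^2$.

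\begin{fact}[\cite{hewett,bujard}]\label{fact:subgroups}
The group $\St_k$ has an element of order $p$ if and only if $k=(p-1)f$ for an integer $f$. In that case, a
nontrivial finite $p$-subgroup is either cyclic of order $p^j$ with $p^{j-1}\mid f$, or it is $Q_8$. The second case
occurs only if $p=2$ and $k\equiv2\pmod4$.
\end{fact}

\begin{lemma}\label{lem:ramification}
Let $k=(p-1)f$, let $q=p^f$, and let $\zeta\in\St_k$ have order $p$. If $x\in\widetilde{E}^2(\CP^\infty)$ is a
complex orientation, then $\zeta x-x=\sum_{i\geq2}c_ix^i$, where $c_i\in\fm$ for $i<q$ and $c_q$ is a unit.
Moreover, $\zeta$ acts trivially on $\pi_*E/\fm$.
\end{lemma}

\begin{proof}
In $\bZ[\zeta]$, the element $(\zeta-1)^{p-1}$ is a unit multiple of $p$. So $\zeta-1$ is an endomorphism of height
$f$, and in any coordinate the automorphism $\zeta$ first differs from the identity in degree $q$. The same holds for
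$\zeta^{-1}$. Modulo $\fm$, the action on $E^*(\CP^\infty)$ is substitution by one of these two automorphisms, and the
action on $\pi_2E$ is multiplication by its linear coefficient.
\end{proof}

Let $M_k\bS=\fib(L_k\bS\to L_{k-1}\bS)$, and call a spectrum monochromatic if it has the form $Y\otimes M_k\bS$. A
monochromatic spectrum $X$ is $E$-local and rationally trivial, and $X\otimes-$ inverts
$K(k)$-equivalences~\cite{hovey-strickland}.

\begin{fact}[Galois descent~\cite{devinatz-hopkins,rognes,mor}]\label{fact:galois}
There is a contravariant functor $T\mapsto E(T)$ from profinite $\GG$-sets to $K(k)$-local
$\mathbf{E}_\infty$-rings. It takes finite disjoint unions to products and cofiltered limits to $K(k)$-local colimits.
For a closed subgroup $H$, write $E^{hH}=E(\GG/H)$. This is $L_{K(k)}\bS$ for $H=\GG$, and it is the usual homotopy
fixed point spectrum for finite $H$. For finite $T$, there is a natural equivalence
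$L_{K(k)}(E\otimes E(T))\simeq\prod_TE$. Finally, $E^{h\GG}$ is a retract of $E^{h\St_k}$~\cite[Sec.~1]{bobkova-goerss}.
\end{fact}

\begin{lemma}\label{lem:cech}
Let $X$ be monochromatic and let $T'\to T$ be a map of profinite $\GG$-sets with a continuous section, not
necessarily equivariant. If $T'_\bullet$ is its \v{C}ech nerve, then $X\otimes E(T)\simeq\Tot(X\otimes E(T'_\bullet))$.
\end{lemma}

\begin{proof}
The spectra $Y$ for which the assertion holds for $Y\otimes X$ form a thick subcategory. By
Fact~\ref{fact:galois}, the functor $E\otimes X\otimes E(-)$ depends only on the underlying profinite set, and the
underlying \v{C}ech nerve is split. So the subcategory contains every $E\otimes Y$. By the theorem of Hopkins and
Ravenel it contains $L_k\bS$, and $L_k\bS\otimes X\simeq X$.
\end{proof}

\section{Norms}\label{sec:norms}

For a finite group $K$, a $K$-ring is an $\mathbf{E}_\infty$-ring in the $\infty$-category $\Sp^{BK}$ of spectra with
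$K$-action. The Euler class of a real representation $V$ is the map $a_V\colon S^{-V}\to\bS$. It vanishes in a
$K$-ring $R$ if $S^{-V}\to\bS\to R$ is null in $\Sp^{BK}$. Throughout, $C=\langle\zeta\rangle$ has order $p$, $\lambda$
is a faithful complex character of $C$, and $a=a_\lambda$.

\begin{construction}[Norms]\label{const:norm}
For $K\subseteq F$, the indexed tensor product is a symmetric monoidal functor $\N_K^F\colon\Sp^{BK}\to\Sp^{BF}$;
see~\cite{hhr}. It preserves the zero object and takes $a_V$ to $a_{\mathrm{Ind}V}$. For an $F$-ring $R$,
multiplication gives a map of $F$-rings $\N_K^FR\to R$. If $R$ is a $C$-ring and $P$ is a module over the underlying
ring, put
$$\N_R(P)=R\otimes_{\N_1^CR}\N_1^CP.$$
This is a symmetric monoidal functor from $R$-modules in $\Sp$ to $R$-modules in $\Sp^{BC}$. The underlying module of
$\N_R(P)$ is the tensor product of the $p$ conjugates of $P$. For a space $Y$, one has
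$\N_R(R\otimes\Sigma^\infty_+Y)\simeq R\otimes\Sigma^\infty_+Y^p$, where $C$ permutes the factors. Applying $\N_R$ to
multiplication by $y\in\pi_0R$ gives a class $\N(y)\in\pi_0R^{hC}$ with underlying class $\prod_i\zeta^iy$.
\end{construction}

\begin{lemma}\label{lem:transfer}
If $R$ is a $C$-ring and $y\in\pi_0R$, then $a\cdot\N(\zeta y-y)=0$.
\end{lemma}

\begin{proof}
The object $\N_1^C(\bS\oplus\bS)$ is the sum of $\bS\oplus\bS$ and copies of $\Sigma^\infty_+C$. Hence $\N$ is additive
modulo transfers. Since $C$ is abelian, $\zeta$ is an automorphism of the $C$-ring $R$, and it induces the identity on
$\pi_0R^{hC}$. By naturality, $\N(\zeta y)=\N(y)$. It follows that $\N(\zeta y-y)$ is a transfer. The underlying map of
$a$ is null, so $a$ kills transfers.
\end{proof}

\begin{theorem}\label{thm:euler}
Let $R$ be a $C$-ring and let $Y$ be a simply connected closed smooth manifold of dimension $2q$. Suppose that there
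are classes $y\in R^0(Y)$ and $\sigma\in R_0(Y)$ such that $\langle\zeta y-y,\sigma\rangle$ is a unit of $\pi_0R$. Then
$a^{pq+1}$ vanishes in $R$.
\end{theorem}

\begin{proof}
Put $z=\zeta y-y$, and regard $\sigma$ and $z$ as maps of $R$-modules $R\to R\otimes\Sigma^\infty_+Y\to R$. Their
composite is an equivalence. So the composite
$$R\xrightarrow{\ \N_R(\sigma)\ }R\otimes\Sigma^\infty_+Y^p\xrightarrow{\ \N_R(z)\ }R$$
is an equivalence of $R$-modules in $\Sp^{BC}$. Let $g\colon\Sigma^\infty_+Y^p\to R$ be the equivariant map adjoint to
$\N_R(z)$. It is enough to show that $g\otimes a^{pq+1}$ is null.

The restriction of $g$ along the diagonal $Y\to Y^p$ is the norm of $z$ in the $C$-ring $R^Y$, where $C$ acts trivially
on $Y$. It is killed by $a$, by Lemma~\ref{lem:transfer}. Therefore $g\otimes a$ factors through $Q\otimes S^{-\lambda}$,
where $Q=\Sigma^\infty(Y^p/Y)$.

The action on $Y^p$ is free away from the diagonal, so $Q$ is built from free cells of dimension at most $2pq$. Hence
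$Q\otimes S^{-pq\lambda}$ is built from free cells of dimension at most $0$. The underlying spectrum of $Q$ is
$2$-connective, because $Y$ is simply connected. So every equivariant map $Q\otimes S^{-pq\lambda}\to Q$ is null. In
particular $Q\otimes a^{pq}$ is null, and so is $g\otimes a^{pq+1}$.
\end{proof}

\begin{corollary}\label{cor:euler}
Let $k=(p-1)f$ and $m=p^{f+1}+1$. If $C\subseteq\St_k$ has order $p$, then $a^m$ vanishes in $E$.
\end{corollary}

\begin{proof}
Take $Y=\CP^q$ with $q=p^f$. Let $y=ux$, where $x$ is a complex orientation and $u\in\pi_2E$ is a unit. Let $\sigma$ be
dual to $y^q$ with respect to the basis $1,y,\ldots,y^q$. The pairing $\langle\zeta y-y,\sigma\rangle$ is a unit by
Lemma~\ref{lem:ramification}.
\end{proof}

\begin{proposition}\label{prop:finite}
With this notation, let $F\subseteq\St_k$ have order $p^j>1$. Then $\exp_\MU(E^{hF})$ and $\eps(E^{hF})$ are at most
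$2mp^{j-1}$.
\end{proposition}

\begin{proof}
By Fact~\ref{fact:subgroups}, $F$ has a unique subgroup $C$ of order $p$, and it is central. Let
$V=\mathrm{Ind}_C^F(m\lambda)$, which has real dimension $2mp^{j-1}$. The group $C$ acts on $V$ by nontrivial scalars, so
$F$ acts freely on the unit sphere $S(V)$. Applying $\N_C^F$ to Corollary~\ref{cor:euler} shows that $a_V$ vanishes in the
$F$-ring $E$. The cofiber of $E\otimes a_V$ is the function spectrum $E^{S(V)}$, so $E$ is an equivariant retract of it.
The skeleta of $S(V)$ give a filtration of $(E^{S(V)})^{hF}$ with $\dim V$ graded pieces, each a finite sum of shifts of
$E$. Now apply Lemma~\ref{lem:formal}.
\end{proof}

\section{D\'ecalage}\label{sec:decalage}

This section bounds the weak exponent for a closed subgroup of $\St_k$ in terms of finite subgroups and their
normalizers. The algebraic input is Scheiderer's profinite version of a theorem of Brown.

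\begin{fact}[\cite{scheiderer}]\label{fact:scheiderer}
Let $W$ be a compact $p$-adic Lie group of dimension $d$ which does not contain $(\bZ/p)^3$. Let $B_0$ be the profinite
$W$-set of nontrivial elementary abelian $p$-subgroups of $W$, and let $B_1$ be the set of strict inclusions between them.
For a discrete $p$-power torsion $W$-module $P$, form the augmented cochain complex
$$K^\bullet(P)=\big(P\to\Cont(B_0,P)\to\Cont(B_1,P)\big)$$
in degrees $0,1,2$. Then the continuous hypercohomology $\Hc^s(W,K^\bullet(P))$ vanishes for $s>d+2$.
\end{fact}

Indeed, $W$ has virtual cohomological dimension $d$ by Lazard~\cite{lazard}, and Scheiderer shows that in degrees
$\geq d+2$ the cohomology of $W$ agrees with the equivariant cohomology of the graph $B_1\rightrightarrows B_0$. If $B_0$ is
empty, the statement is Serre's theorem~\cite{serre}. The sets $B_0$ and $B_1$ have finitely many orbits, since $W$ has
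finitely many conjugacy classes of finite $p$-subgroups~\cite[Chap.~4]{ddms}.

Now let $H\subseteq\St_k$ be closed, let $F\subseteq H$ be a finite normal $p$-subgroup, and put $W=H/F$. The dimension of
$W$ is at most $k^2$. By Fact~\ref{fact:subgroups}, $W$ does not contain $(\bZ/p)^3$, and $B_1$ is empty unless $F$ is the
center of a copy of $Q_8$. For a profinite $W$-set $T$, write $E[T]=E(\GG\times_HT)$. Thus $E[\ast]=E^{hH}$ and
$E[W]=E^{hF}$.

\begin{proposition}\label{prop:step}
In this situation,
$$\eps(M_k\bS\otimes E^{hH})\leq(k^2+3)\,\eps(E^{hF})+\eps(M_k\bS\otimes E[B_0])+\eps(M_k\bS\otimes E[B_1]).$$
\end{proposition}

The proof follows a construction and a lemma.

\begin{construction}
If $\Psi$ is a contravariant functor from profinite $W$-sets to spectra, let $\Psi\langle B\rangle$ be the fiber of the map
from $\Psi(\ast)$ to the equalizer of $\Psi(B_0)\rightrightarrows\Psi(B_1)$. For monochromatic $X$, set
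$\Phi(X)=(X\otimes E[-])\langle B\rangle$. The map $\GG\times_H(W\times T)\to\GG\times_HT$ is a principal $W$-bundle over a
profinite set, so it has a continuous section. Lemma~\ref{lem:cech} gives
$$\Phi(X)\simeq\Tot\Big(\big(X\otimes E[W^{\bullet+1}\times-]\big)\langle B\rangle\Big).$$
Define a filtration on $\Phi(X)$, functorial in $X$, by
$$\D^i\Phi(X)=\Tot\Big(\big(\tau_{\geq i}(X\otimes E[W^{\bullet+1}\times-])\big)\langle B\rangle\Big).$$
When $B_0$ is empty, this is the d\'ecalage of the \v{C}ech filtration; compare~\cite{levine}
and~\cite[Sec.~9]{antieau}.
\end{construction}

\begin{lemma}\label{lem:ghost}
Let $X_{k^2+3}\to\cdots\to X_0$ be maps of monochromatic spectra, each of which is zero on $\pi_*(-\otimes E^{hF})$. Then
their composite is zero on $\pi_*\Phi$.
\end{lemma}

\begin{proof}
Let $P_i=\pi_i(X\otimes E^{hF})$. By Fact~\ref{fact:galois}, this is a discrete $p$-power torsion $W$-module, and
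$\pi_i(X\otimes E[T])\cong\Cont(T,P_i)^W$ for every free profinite $W$-set $T$. So there are natural isomorphisms
$$\pi_{i-s}\,\gr^i_\D\Phi(X)\cong\Hc^s(W,K^\bullet(P_i)).$$
By Fact~\ref{fact:scheiderer}, $\gr^i_\D\Phi(X)$ is $(i-k^2-2)$-connective. The filtration is complete, because Whitehead
towers of spectra are complete. It follows that $\pi_0\D^{k^2+3}\Phi(X)=0$. The cofiber of $\D^0\Phi(X)\to\Phi(X)$ is a limit
of $(-1)$-truncated spectra, so every class in $\pi_0\Phi(X)$ lifts to $\D^0$.

Each of the given maps is zero on all $P_i$, and hence on the homotopy groups of all graded pieces. It therefore takes a class
which lifts to $\D^i$ to a class which lifts to $\D^{i+1}$. This proves the claim on $\pi_0$. The other degrees follow by
shifting.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $e=\eps(E^{hF})$ and let $Y$ be any spectrum. Apply Lemma~\ref{lem:ghost} to
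$X_i=I^{\otimes ie}\otimes Y\otimes M_k\bS$. Since $\Phi$ is given by tensoring with a fixed spectrum, this shows that
$\eps(\Phi(M_k\bS))\leq(k^2+3)e$. The spectrum $M_k\bS\otimes E^{hH}$ has a finite filtration with graded pieces
$\Phi(M_k\bS)$, $\Sigma^{-1}M_k\bS\otimes E[B_1]$, and $M_k\bS\otimes E[B_0]$. Conclude by Lemma~\ref{lem:formal}.
\end{proof}

\section{Vanishing lines}\label{sec:upper}

\begin{proposition}\label{prop:layer}
Let $1\leq k\leq n$. If $p-1$ does not divide $k$, then $\eps(M_k\bS)\leq k^2+3$. If $k=(p-1)f$, then
$\eps(M_k\bS)\leq(k^2+3)(1+35kp^f)$.
\end{proposition}

\begin{proof}
Let $\delta_j$ be the supremum of $\eps(M_k\bS\otimes E^{hH})$ over the closed subgroups $H\subseteq\St_k$ which have a finite
normal $p$-subgroup of order at least $p^j$. Put $\delta_j=0$ if there are none, as happens for large $j$. Since $M_k\bS$ is a
retract of $M_k\bS\otimes E^{h\St_k}$, we have $\eps(M_k\bS)\leq\delta_0$. If $p-1$ does not divide $k$, then $F$ is trivial and
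$B_0$ is empty in Proposition~\ref{prop:step}, which gives the first claim.

Suppose that $k=(p-1)f$. Let $m=p^{f+1}+1$, and set $e_0=1$ and $e_j=2mp^{j-1}$ for $j\geq1$. Let $F$ be normal in $H$ of order
$p^j$. By Proposition~\ref{prop:finite} and Lemma~\ref{lem:formal}(iv), $\eps(E^{hF})\leq e_j$. Each of $E[B_0]$ and $E[B_1]$ is a
finite sum of spectra $E^{hH'}$, where $H'\subseteq H$ is the stabilizer of a subgroup $A\subseteq H/F$ or of an inclusion
$A'\subset A$. The preimage of $A$ is a normal $p$-subgroup of $H'$ of order at least $p^{j+1}$. Proposition~\ref{prop:step} gives
$$\delta_j\leq(k^2+3)e_j+\gamma_j\delta_{j+1},$$
where $\gamma_j=1$, except that $\gamma_1=2$ if $p=2$ and $k\equiv2\pmod4$.

Unwinding the recursion gives $\delta_0\leq(k^2+3)(1+2m\theta)$, with $\theta$ as follows. If all finite $p$-subgroups are cyclic,
then $\theta$ is the sum of the powers of $p$ dividing $f$, so $\theta\leq2f$. In the remaining case, the possible nontrivial orders
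are $2,4,8$, and $\theta=1+2(2+4)=13$ while $f\geq2$. In both cases $\theta\leq7f$. Finally, $fp\leq2k$ and $p^f\geq2$, so
$2m\theta\leq14(fp\cdot p^f+f)\leq35kp^f$.
\end{proof}

\begin{theorem}\label{thm:upper}
If $n\geq1$ and $f=\lfloor n/(p-1)\rfloor$, then $\exp_{E_n}(L_n\bS)\leq600\,n^3p^f$.
\end{theorem}

\begin{proof}
The chromatic filtration of $L_n\bS$ has graded pieces $\mathrm{H}\bQ,M_1\bS,\ldots,M_n\bS$. By Lemma~\ref{lem:formal} and
Proposition~\ref{prop:layer},
$$\eps(L_n\bS)\leq1+n(n^2+3)+35n(n^2+3)\sum_{i=1}^fp^i\leq1+4n^3+280\,n^3p^f\leq285\,n^3p^f.$$
Now use Lemma~\ref{lem:formal}(iii).
\end{proof}

\section{Sparseness}\label{sec:sparse}

It remains to prove the lower bounds. Let $k=(p-1)f$ with $f\geq1$, let $q=p^f$, and let $C=\langle\zeta\rangle\subseteq\St_k$ have
order $p$. At the prime $2$, the following consequence of the computation of Hahn and Shi suffices.

\begin{fact}[\cite{hahn-shi}]\label{fact:hahnshi}
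Let $p=2$. In the homotopy fixed point spectral sequence for $C$ acting on $E$, a class in $\Hc^s(C,\pi_0E)$ with nonzero image in
$\Hc^s(C,\bF_{2^k})$ is not hit by a $\dd_r$ with $r<2^{k+1}-1$. Moreover, $a^s$ does not vanish in $E$ if $2s<2^{k+1}-1$.
\end{fact}

For odd $p$, we construct an equivariant module with a long gap in its homotopy groups just below degree $0$.

\begin{construction}
Let $p$ be odd. The centralizer of $\bQ_p(\zeta)$ in the division algebra has degree $f$ over $\bQ_p(\zeta)$, so it contains an
unramified extension of degree $f$. Hence there is a cyclic group $\mu\subseteq\St_k$ of order $q-1$ which commutes with $C$. Let
$R=E^{h\mu}$. This is a $C$-ring, and $R\to E$ has an equivariant retraction given by averaging.

The group $\mu$ acts faithfully on the line $(\pi_*E/\fm)_2$. Choose a unit $u\in\pi_2E$ which is an eigenvector for $\mu$. Then
$\pi_*E$ is free over $\pi_*R=(\pi_*E)^\mu$ on $1,u,\ldots,u^{q-2}$. In particular $R$ is even, and we fix a complex orientation $x$ of
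$R$. Let $v_i\in\pi_{2(p^i-1)}R$ be the coefficient of $x^{p^i}$ in the $p$-series. By faithful flatness, $\pi_*R$ is a graded regular
local ring whose maximal homogeneous ideal $\fn$ is generated by the regular sequence $v_0,\ldots,v_{k-1}$. Its graded residue field is
$\kappa=\bF_{p^k}[u^{\pm(q-1)}]$, and $C$ acts trivially on $\kappa$. Write $\zeta x-x=\sum_{i\geq2}c_ix^i$ and set
$$t_j=c_{p^j}\in\pi_{2(p^j-1)}R\qquad(1\leq j<f).$$
\end{construction}

\begin{lemma}\label{lem:ideal}
The ideal $\fn$ is generated by $(\zeta-1)\pi_*R$ and $t_1,\ldots,t_{f-1}$.
\end{lemma}

\begin{proof}
These elements lie in $\fn$ by Lemma~\ref{lem:ramification}. Let $\Lambda$ be the quotient of $\pi_*R$ by the ideal they generate. Since
$C$ acts trivially on $\Lambda$, the series $g(x)=\zeta x$ is an automorphism of the formal group law over $\Lambda$. An endomorphism of a
formal group of finite height over a complete noetherian local ring is determined by its reduction~\cite{lubin-tate}. This applies to
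$\Lambda$ after the faithfully flat extension which adjoins $u$. Hence $1+g+\cdots+g^{p-1}=0$ in the endomorphism ring, and $[p]$ is a
unit multiple of $h^{p-1}$, where $h=g-1$.

Suppose that $2\leq i<q$ and that $c_l=0$ in $\Lambda$ for all $l<i$. Then $h(x)=c_ix^i+\cdots$. Since $h$ is a homomorphism,
$c_i((x+y)^i-x^i-y^i)=0$. This forces $c_i=0$ unless $i$ is a power of $p$, in which case $c_i$ is some $t_j$ and is again zero. So $h(x)$
is divisible by $x^q$, and $[p](x)$ is divisible by $x^{q^{p-1}}=x^{p^k}$. Therefore $v_0,\ldots,v_{k-1}$ vanish in $\Lambda$.
\end{proof}

\begin{lemma}\label{lem:gap}
Let $M=\N_R(R/t_1\otimes_R\cdots\otimes_RR/t_{f-1})$, with its natural equivariant map $R\to M$.
\begin{enumerate}
\item[{\em (i)}] $\pi_iM=0$ for $-q\leq i\leq-1$.
\item[{\em (ii)}] The reduction $\pi_0R\to\bF_{p^k}$ factors equivariantly through $\pi_0M$.
\end{enumerate}
\end{lemma}

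\begin{proof}
Consider degrees modulo $2(q-1)$. The degree of $v_i$ is congruent to $2(p^j-1)$, where $0\leq j<f$ is the residue of $i$ modulo $f$, and
these $f$ classes are distinct. So $\fn/\fn^2=\bigoplus_{j=0}^{f-1}V_j$, where $V_j$ is the part in degrees congruent to $2(p^j-1)$. Each
$V_j$ is a $\kappa[C]$-module of dimension $p-1$ over $\kappa$. Every element of $\pi_*R$ whose degree is not congruent to $0$ lies in
$\fn$. So Lemma~\ref{lem:ideal} shows that, for $j\geq1$, the coinvariants of $V_j$ are spanned by $t_j$. By Nakayama's lemma $V_j$ is
cyclic on $t_j$, and therefore it has basis $t_j,\zeta t_j,\ldots,\zeta^{p-2}t_j$.

The elements $\zeta^it_j$, for $0\leq i\leq p-2$ and $1\leq j<f$, are thus part of a regular system of parameters. Let $\overline{R}$ be the
tensor product over $R$ of their cofibers. Then $\pi_*\overline{R}$ is the corresponding quotient ring of $\pi_*R$. Its residue field
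$\kappa$ and its cotangent space $V_0$ lie in degrees congruent to $0$. By Krull's intersection theorem, so does all of $\pi_*\overline{R}$.

The underlying module of $M$ is the tensor product of $\overline{R}$ with the modules $R/\zeta^{p-1}t_j$. Hence the cofiber of
$\overline{R}\to M$ has a finite filtration whose graded pieces are suspensions of $\overline{R}$ by nonempty sums of distinct integers
$2p^j-1$, with $1\leq j<f$. As $p$ is odd, any such sum is at least $5$ and at most $2(q-p)/(p-1)\leq q-p$. So the homotopy of $M$ lies in
degrees congruent to $0,\ldots,q-p$. Since $q-p-2(q-1)<-q$, this proves (i). It also shows that $\pi_0\overline{R}\cong\pi_0M$. Thus
$\pi_0R\to\pi_0M$ is surjective with kernel contained in $\fn$, which proves (ii).
\end{proof}

From now on $p$ is again arbitrary. Let $\beta\in\Hc^2(C,\bZ)$ be the first Chern class of $\lambda$.

\begin{proposition}\label{prop:nonzero}
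If $2s\leq q$, then $a^s$ does not vanish in $E$.
\end{proposition}

\begin{proof}
For $p=2$ use Fact~\ref{fact:hahnshi}. Let $p$ be odd and suppose that $a^s$ vanishes in $E$. Then it vanishes in the retract $R$, so the
composite
$$\bS\to S^{s\lambda}\otimes\tau_{\geq0}M\to S^{s\lambda}\otimes M$$
is equivariantly null. By Lemma~\ref{lem:gap}(i), the fiber of the second map has homotopy only in negative degrees. So the first map is
null. But by Lemma~\ref{lem:gap}(ii), it maps to $\beta^s\neq0$ in $\Hc^{2s}(C,\bF_{p^k})$.
\end{proof}

\begin{lemma}\label{lem:munull}
If $g$ is a map in $\Sp^{BC}$ whose underlying map is null, then $\MU\otimes(E\otimes g)^{hC}$ is null.
\end{lemma}

\begin{proof}
By the proof of Proposition~\ref{prop:finite}, $E$ lies in the thick subcategory of $\Sp^{BC}$ generated by induced objects. So
$\MU\otimes(E\otimes g)^{hC}\simeq(A\otimes g)^{hC}$, where $A=\MU\otimes E$. The orientation of $A$ coming from $\MU$ is $C$-invariant.
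Expanding an orientation $x$ of $E$ in terms of it shows that the coefficients of $\zeta x-x$ lie in the ideal generated by
$(\zeta-1)\pi_*A$. By Lemma~\ref{lem:ramification}, this is the unit ideal. Hence $\pi_*A$ is a $C$-Galois extension of its invariants, and
there is a class $w\in\pi_0A$ with $\sum_i\zeta^iw=1$~\cite[Sec.~1]{chr}.

The transfer of $w$ is then a unit of $\pi_0A^{hC}$. For an $A$-module $X$ in $\Sp^{BC}$, multiplication by this transfer on $X^{hC}$ factors
through the map $X^{hC}\to X$, which is therefore split injective. Taking $X$ to be the target of $A\otimes g$ proves the lemma.
\end{proof}

\begin{theorem}\label{thm:lower}
One has $\exp_\MU(E^{hC})\geq q$. Consequently $\exp_\MU(L_n\bS)\geq p^{\lfloor n/(p-1)\rfloor}$ for all $n\geq1$.
\end{theorem}

\begin{proof}
The map $S^0\to S^\lambda$ factors through the unreduced suspension of a free orbit in the unit circle, and both factors are null on
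underlying spectra. By Lemma~\ref{lem:munull}, the map $E^{hC}\to(E\otimes S^{s\lambda})^{hC}$ is a composite of $2s$ maps which are null
after tensoring with $\MU$. It is nonzero for $s=\lfloor q/2\rfloor$ by Proposition~\ref{prop:nonzero}. By Lemma~\ref{lem:formal}(v), its
target has exponent at least $2s+1\geq q$.

A module over a ring is a retract of its tensor product with the ring, so its exponent is at most that of the ring. The target is an
$E^{hC}$-module, which proves the first claim. For the second, take $f=\lfloor n/(p-1)\rfloor$. If $f=0$ there is nothing to prove.
Otherwise $k\leq n$, and $E^{hC}$ is an $L_n\bS$-module.
\end{proof}

The same lower bound holds for $L_{K(k)}\bS$ and for $E^{hF}$ with $C\subseteq F$, since $E^{hC}$ is a module over each of them. Finally,
long differentials occur in the spectral sequence of the sphere itself.

\begin{proposition}\label{prop:long}
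At height $k=(p-1)f$, the spectral sequence~\eqref{eq:descent} has a nonzero $\dd_r$ with $r>p^f$.
\end{proposition}

\begin{proof}
Choose a finite quotient $G$ of $\GG$ into which $C$ injects, and let $l=[G:C]$. The total Chern class of the regular representation of
$G$ restricts to $(1-\beta^{p-1})^l$ on $C$. So there is a torsion class $z\in\Hc^{2(p-1)l}(\GG,\pi_0E)$ all of whose powers have nonzero
image in $\Hc^*(C,\bF_{p^k})$. By the Leibniz rule, we may replace $z$ by a power and assume that it is a cycle for $\dd_2,\ldots,\dd_q$.

No power of $z$ is hit by one of these differentials. For $p=2$, this follows by restricting to $C$ and using Fact~\ref{fact:hahnshi}. For
odd $p$, restrict to $\mu\times C$, which gives the homotopy fixed point spectral sequence for $C$ acting on $R$, and then map to that of
$M$. The image of a power of $z$ in $\Hc^*(C,\pi_0M)$ is nonzero by Lemma~\ref{lem:gap}(ii). A $\dd_r$ which hits it has source in
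$\Hc^*(C,\pi_{1-r}M)$, and this group is zero for $2\leq r\leq q$ by Lemma~\ref{lem:gap}(i).

Thus the $\E_{q+1}$-page is nonzero in arbitrarily high filtration. By Theorem~\ref{thm:upper} and Lemma~\ref{lem:line}, a later page is
not.
\end{proof}

\end{document}
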